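\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,bm}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cla}{\mathcal{A}}
\newcommand{\clb}{\mathcal{B}}
\newcommand{\clc}{\mathcal{C}}
\newcommand{\cld}{\mathcal{D}}
\newcommand{\clh}{\mathcal{H}}
\newcommand{\clk}{\mathcal{K}}
\newcommand{\clm}{\mathcal{M}}
\newcommand{\clq}{\mathcal{Q}}
\newcommand{\clr}{\mathcal{R}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\NI}{\noindent}

\newtheorem{Theorem}{\sc Theorem}[section]
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\newtheorem{Proposition}[Theorem]{\sc Proposition}
\newtheorem{Corollary}[Theorem]{\sc Corollary}

\begin{document}

\title[Symmetrized Polydisc and Rational Dilation]{Operator Theory on
Symmetrized Polydisc and the Failure of Rational Dilation beyond
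Dimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Agler and Young showed that commuting pairs with the symmetrized
bidisc as a spectral set have normal boundary dilations, and Sarkar
realized the dilation, uniquely, on the Sz.-Nagy and Foias model
space. We examine how much of this survives in higher dimensions.

\NI For the symmetrized polydisc $\Gamma_n$ we prove that every
$\Gamma_n$-contraction has a boundary dilation for all polynomials
which are affine in the first $n-1$ variables. This gives a unique
functional model, which for $n=2$ is Sarkar's. A full dilation exists
for every $\Gamma_n$-contraction on $\C^k$ if and only if $n\le2$ or
$k\le2$; the $3\times3$ counterexamples are explicit.

\NI No other domain of dimension at least three does better. We prove
that rational dilation fails on \emph{every} compact subset of $\C^d$,
$d\ge3$, with non-empty interior, and that it already fails for
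$6\times6$ matrices.
\end{abstract}

\maketitle

\section{Introduction}

A compact set $K\subseteq\C^d$ is a \textit{spectral set} for a
commuting tuple of operators $T=(T_1,\ldots,T_d)$ on $\clh$ if it
contains the joint spectrum of $T$ and
\[\|f(T)\|\le\|f\|_K:=\sup_K|f|\]
for every $f$ in $\Rat(K)$, the algebra of rational functions with
poles off $K$. One says that \textit{rational dilation holds} on $K$
if each such $T$ admits a commuting tuple $N$ of normal operators on a
larger space, with joint spectrum in the Shilov boundary of $K$, such
that
\[f(T)=\bm{P}_{\clh}f(N)|_{\clh}\qquad(f\in\Rat(K)).\]
Here $\bm{P}_{\clh}$ denotes the orthogonal projection onto $\clh$.
Rational dilation holds on the disc \cite{NF}, the annulus \cite{A1}
and the bidisc \cite{An}. It fails on triply connected planar domains
\cite{DM} and on the tridisc \cite{Par}.

Let $\pi_n:\C^n\to\C^n$ be the map whose components are the elementary
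symmetric polynomials, $n\ge2$. The \textit{symmetrized polydisc} is
\[\Gamma_n=\pi_n(\overline{\D}^n),\]
and a commuting tuple $(S_1,\ldots,S_{n-1},P)$ with $\Gamma_n$ as a
spectral set is a \textit{$\Gamma_n$-contraction}. Agler and Young
\cite{AY1,AY2} proved that rational dilation holds on $\Gamma_2$.
Sarkar \cite{S} then showed that a completely non-unitary
$\Gamma_2$-contraction dilates to a unique pair
\[\big((A+A^*M_z)\oplus U_1,\ M_z\oplus M_{e^{it}}\big)\]
on the Sz.-Nagy and Foias space of $P$. He pointed to $\Gamma_n$ and
related higher dimensional domains as the next cases to consider.

For $n\ge3$, functional models have been constructed in varying
generality in \cite{BR,P2,BP,MPP}, but dilations only under extra
hypotheses. A counterexample on $\Gamma_3$ was announced in \cite{P1},
with commutation relations among the fundamental operators as the
obstruction. Relations of this kind have turned out not to be
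necessary for a dilation; see \cite{BS} for the tetrablock and
\cite{GPP,Paul} for $\Gamma_n$. As far as we know, the dilation
problem has remained open on $\Gamma_n$ for each $n\ge3$.

Other domains have been treated one class at a time. Rational dilation
fails on the unit ball of any norm on $\C^d$, $d\ge3$, by work of
Paulsen and Ricard (see \cite{Pa1} and \cite[Chapter 3]{Pi}), and on
strongly pseudoconvex domains in several variables, by work of Meyer
\cite{Me}. Recently Mandal and Ray \cite{MR} proved that it fails on
the tetrablock, by computing the cotangent operator space of that
domain at the origin. Failure on the pentablock, the hexablock and
several generalized tetrablocks has since been deduced from known
cases \cite{X1,GMPP,X2}. Pal and Tomar \cite{PT} had observed that no
domain in $\C^3$ is known on which rational dilation holds.

We prove that there is no such domain. \textit{Rational dilation fails
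on every compact subset of $\C^d$, $d\ge3$, with non-empty interior}
(Corollary \ref{allsets}). More generally, it fails for every function
algebra having three independent bounded point derivations at one
point (Theorem \ref{derivations}). The restriction on $d$ is sharp, by
the theorems of And\^o and of Agler and Young.

On $\Gamma_n$ we can be more precise in both directions. Every
$\Gamma_n$-contraction does have a boundary dilation for the
polynomials which are affine in $s_1,\ldots,s_{n-1}$ and arbitrary in
the last variable (Theorem \ref{affine}). From this we derive a unique
functional model for all $n$, containing Sarkar's theorem as the case
$n=2$ (Theorem \ref{model}). On the other hand, \textit{all
$\Gamma_n$-contractions on $\C^k$ have a full dilation if and only if
$n\le2$ or $k\le2$} (Theorem \ref{range}).

The paper is arranged as follows.

Section 2 fixes notation and collects the known results that we use.

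Section 3 contains the affine dilation and the functional model.

Section 4 proves the failure of rational dilation on arbitrary sets of
dimension at least three.

Section 5 gives the $3\times3$ counterexamples on $\Gamma_n$.

Section 6 discusses other domains, an obstruction in dimension two and
the questions that remain.

Hilbert spaces are complex and separable throughout.

\section{Preliminaries}

We denote the coordinates on $\Gamma_n$ by $s_1,\ldots,s_{n-1},p$, and
put $s_0=1$, $S_0=I$ and $S_n=P$. The set $\Gamma_n$ is polynomially
convex, it contains the open set $\G_n=\pi_n(\D^n)$, and its Shilov
boundary is
\[b\Gamma_n=\pi_n(\T^n)=\{(s_1,\ldots,s_{n-1},p)\in\Gamma_n:|p|=1\}\]
(see \cite{BR}). By the Oka--Weil theorem, the spectral set and
dilation properties on $\Gamma_n$ may be tested on polynomials.

A \textit{$\Gamma_n$-unitary} is a commuting tuple of normal operators
with joint spectrum in $b\Gamma_n$. A \textit{$\Gamma_n$-isometry} is
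the restriction of a $\Gamma_n$-unitary to a joint invariant subspace.
Thus a tuple has a $\Gamma_n$-isometric dilation exactly when it has a
$\Gamma_n$-unitary dilation. A $\Gamma_n$-contraction is called
\textit{c.n.u.} if $P$ is completely non-unitary.

A spectral set $K$ for $T$ is \textit{complete} if
$\|F(T)\|\le\sup_K\|F\|$ for all matrices $F$ over $\Rat(K)$. This is
clearly the case when $T$ has a normal dilation with joint spectrum
anywhere in $K$. The converse is in \cite{Ar}.

\begin{Theorem}\label{arveson}
\textsf{(Arveson)} If $K$ is a complete spectral set for $T$, then $T$
has a normal dilation with joint spectrum in the Shilov boundary of
$K$.
\end{Theorem}

We also use the following results from \cite{AY1,AY2}.

\begin{Theorem}\label{AY}
\textsf{(Agler and Young)} Every $\Gamma_2$-contraction has a
$\Gamma_2$-unitary dilation. A commuting pair $(W,V)$ is a
$\Gamma_2$-isometry if and only if $V$ is an isometry, $W=W^*V$ and
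$\|W\|\le2$.
\end{Theorem}

Let $P$ be a c.n.u. contraction with defect spaces $\cld_P$,
$\cld_{P^*}$ and characteristic function $\Theta_P$. Put
$\Delta_P=(I-\Theta_P^*\Theta_P)^{1/2}$ on $\T$, and
\[\clr_P=\overline{\Delta_PL^2_{\cld_P}(\T)},\qquad
\clh_P=H^2_{\cld_{P^*}}(\D)\oplus\clr_P,\]
\[\clq_P=\clh_P\ominus\{\Theta_Pf\oplus\Delta_Pf:
f\in H^2_{\cld_P}(\D)\}.\]
Write $U=M_{e^{it}}|_{\clr_P}$ and $V=M_z\oplus U$. By the theorem of
Sz.-Nagy and Foias \cite{NF}, $P$ may be identified with
$\bm{P}_{\clq_P}V|_{\clq_P}$, the space $\clq_P$ is $V^*$-invariant,
and $V$ is the minimal isometric dilation of $P$. With this
identification, Theorems 4.2 and 5.6 of \cite{S} read as follows.

\begin{Theorem}\label{sarkar}
\textsf{(Sarkar)} Let $(S,P)$ be a c.n.u. $\Gamma_2$-contraction.
There are a unique $A\in\clb(\cld_{P^*})$ of numerical radius at most
one and a unique $\Gamma_2$-unitary $(U_1,U)$ on $\clr_P$ such that
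\[S=\bm{P}_{\clq_P}\big((A+A^*M_z)\oplus U_1\big)|_{\clq_P}.\]
The pair $((A+A^*M_z)\oplus U_1,V)$ is a $\Gamma_2$-isometric dilation
of $(S,P)$.
\end{Theorem}

Let $K$ be a compact Hausdorff space, $\cla$ a unital subalgebra of
$C(K)$ and $w\in K$. A \textit{point derivation} at $w$ is a linear
map $D$ on $\cla$, with scalar or matrix values, satisfying
\[D(fg)=f(w)Dg+g(w)Df.\]
In particular $D1=0$. Our counterexamples are homomorphisms of the
type introduced by Parrott \cite{Par}. The next lemma is due to Misra
and Paulsen \cite{Mi,Pa1}.

\begin{Lemma}\label{parrott}
Let $D$ be a point derivation at $w$ with values in the $a\times b$
matrices. Suppose that $\|Df\|\le\|f\|_K$ whenever $f(w)=0$. Then
\[\rho(f)=\begin{bmatrix}f(w)I_a&Df\\0&f(w)I_b\end{bmatrix}\]
is a contractive unital homomorphism of $\cla$.
\end{Lemma}

\NI\textsf{Proof.} Clearly $\rho$ is a bounded unital homomorphism,
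and the hypotheses pass to the closure of $\cla$. Let $\|f\|_K<1$ and
$c=f(w)$. Then $g=(f-c)/(1-\bar cf)$ lies in that closure, vanishes at
$w$ and has norm at most one. Hence $\rho(g)$ is a contraction. By von
Neumann's inequality, so is
$\rho(f)=(\rho(g)+c)(I+\bar c\rho(g))^{-1}$. \qed

\section{Representation of $\Gamma_n$-contractions}

In this section we prove the positive results. Let
\[\clm_n=\operatorname{span}\{s_kp^m:0\le k\le n-1,\ m\ge0\},\qquad
\iota(z)=\pi_n(z,\ldots,z).\]
Since $(s_kp^m)\circ\iota=\binom nkz^{k+nm}$, the map
$f\mapsto f\circ\iota$ is a linear bijection of $\clm_n$ onto $\C[z]$.
We first show that it is an isometry. This is a variant of the
Grace--Walsh--Szeg\H{o} coincidence theorem.

\begin{Lemma}\label{diagonal}
For every $f\in\clm_n$ we have $\|f\|_{\Gamma_n}=\|f\circ\iota\|_{\T}$.
\end{Lemma}

\NI\textsf{Proof.} The function $|f\circ\pi_n|$ attains its maximum
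over $\overline{\D}^n$ on $\T^n$. Among the points of $\T^n$ where it
does so, choose $z$ with $|z_1+\cdots+z_n|$ as large as possible. It
suffices to show that all coordinates of $z$ are equal.

Suppose, say, that $z_1\ne z_2$. Write $z_1=ce^{i\theta}$ and
$z_2=ce^{-i\theta}$ with $c\in\T$, so that $x_0=2\cos\theta$ lies in
$(-2,2)$. For $x\in[-2,2]$, let $z(x)\in\T^n$ be obtained from $z$ by
replacing $z_1,z_2$ with the roots of $\lambda^2-cx\lambda+c^2$. Along
this path $p$ is constant and each $s_k$ is an affine function of $x$.
Hence $|f(\pi_n(z(x)))|$ is a convex function of $x$ with a maximum at
the interior point $x_0$, and so it is constant. But
$|cx+z_3+\cdots+z_n|^2$ is strictly convex, so it is larger at one of
the endpoints than at $x_0$. This contradicts the choice of $z$. \qed

\begin{Theorem}\label{affine}
Let $\bm S=(S_1,\ldots,S_{n-1},P)$ be a $\Gamma_n$-contraction on
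$\clh$. Then there is a unitary $Z$ on a space containing $\clh$ such
that
\begin{equation}\label{moments}
S_kP^m=\binom nk\bm{P}_{\clh}Z^{k+nm}|_{\clh}
\qquad(0\le k\le n-1,\ m\ge0).
\end{equation}
In other words, the $\Gamma_n$-unitary $\iota(Z)$ satisfies
$f(\bm S)=\bm{P}_{\clh}f(\iota(Z))|_{\clh}$ for all $f\in\clm_n$. In
particular, $\|F(\bm S)\|\le\sup_{\Gamma_n}\|F\|$ for every matrix $F$
over $\clm_n$.
\end{Theorem}

\NI\textsf{Proof.} By Lemma \ref{diagonal}, the formula
$\varphi(f\circ\iota)=f(\bm S)$, $f\in\clm_n$, defines a unital
contractive linear map on $\C[z]\subseteq C(\T)$. Such a map extends
to a positive map on the trigonometric polynomials
\cite[Proposition 2.12]{Pa2}, and hence on $C(\T)$. A positive map on
$C(\T)$ is completely positive \cite[Theorem 3.11]{Pa2}. Stinespring's
theorem now provides a unitary $Z$ with
$\varphi(z^j)=\bm{P}_{\clh}Z^j|_{\clh}$ for all $j\ge0$. This is
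\eqref{moments}, and the other statements follow. \qed

\vspace{0.1in}

We obtain the functional model by compressing the powers of $Z$. The
shape of the model is familiar from \cite{S,P2,BP,MPP}. What we add is
its derivation from \eqref{moments}, which needs no hypothesis on the
fundamental operators, and the joint positivity condition
\eqref{positivity}.

\begin{Theorem}\label{model}
Let $\bm S=(S_1,\ldots,S_{n-1},P)$ be a c.n.u. $\Gamma_n$-contraction
on $\clq_P$. There are unique operators $W_1,\ldots,W_{n-1}$ on
$\clh_P$ such that
\begin{equation}\label{lift}
W_kV=VW_k,\qquad W_k=W_{n-k}^*V,\qquad
S_k=\bm{P}_{\clq_P}W_k|_{\clq_P}.
\end{equation}
They satisfy $W_k^*|_{\clq_P}=S_k^*$ and have the form
\[W_k=(A_k+A_{n-k}^*M_z)\oplus U_k,\]
where $(U_1,\ldots,U_{n-1},U)$ is a $\Gamma_n$-unitary on $\clr_P$ and
the operators $A_k\in\clb(\cld_{P^*})$ satisfy
\begin{equation}\label{positivity}
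I+2\re\sum_{k=1}^{n-1}\binom nk^{-1}\zeta^kA_k\ge0\qquad(\zeta\in\T).
\end{equation}
\end{Theorem}

\NI\textsf{Proof.} Write $\clh=\clq_P$ and take $Z$ from Theorem
\ref{affine}. By \eqref{moments} with $k=0$, the restriction of $Z^n$
to $\clk=\bigvee_{m\ge0}Z^{nm}\clh$ is a minimal isometric dilation of
$P$. So we may identify $\clk$ with $\clh_P$ and $Z^n|_{\clk}$ with
$V$. Define
\[W_k=\binom nk\bm{P}_{\clk}Z^k|_{\clk}\qquad(0\le k\le n-1).\]
Since $Z$ is unitary, $V^*W_kV=W_k$, and $W_{n-k}^*V=W_k$ for
$k\ge1$. For $h\in\clh$, \eqref{moments} gives
\[\bm{P}_{\clh}W_kV^mh=S_kP^mh=S_k\bm{P}_{\clh}V^mh.\]
Hence $\bm{P}_{\clh}W_k=S_k\bm{P}_{\clh}$, that is,
$W_k^*|_{\clh}=S_k^*$. The commutator $X=W_kV-VW_k$ therefore
satisfies
\[V^*X=0,\qquad\bm{P}_{\clh}X=(S_kP-PS_k)\bm{P}_{\clh}=0.\]
As $\clh+V\clk$ is dense in $\clk$, we get $X=0$. This proves
\eqref{lift}.

For uniqueness, let $(X_k)$ be the difference of two solutions of
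\eqref{lift}, and let $h,h'\in\clh$. For $a\ge0$ and $b\ge1$ we have
\[\langle X_kV^ah,h'\rangle=\langle X_kh,P^{*a}h'\rangle=0,\qquad
\langle X_kh,V^bh'\rangle=\langle h,X_{n-k}V^{b-1}h'\rangle=0.\]
Since $V^*X_kV=X_k$, it follows that
$\langle X_kV^ah,V^bh'\rangle=0$ for all $a,b\ge0$. By minimality,
$X_k=0$.

Next, $\clr_P=\bigcap_mV^m\clk$ is invariant under $W_k$ and under
$W_k^*=V^*W_{n-k}$. Thus $W_k=M_{\Phi_k}\oplus U_k$, where $\Phi_k$ is
a bounded analytic $\clb(\cld_{P^*})$-valued function. The second
relation in \eqref{lift} says that $\Phi_k=z\Phi_{n-k}^*$ on $\T$.
Comparing Fourier coefficients, we find that $\Phi_k=A_k+A_{n-k}^*z$
with $A_k=\Phi_k(0)$.

Let $e\in\ker V^*=\cld_{P^*}$. For $0\le k\le n-1$ and $m\ge0$,
\[\binom nk\langle Z^{k+nm}e,e\rangle=\langle V^mW_ke,e\rangle.\]
This is zero if $m\ge1$, and it is $\langle A_ke,e\rangle$ if $m=0$
and $k\ge1$. The spectral measure of $Z$ at $e$ therefore has the
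density
\[\|e\|^2+2\re\sum_{k=1}^{n-1}\binom nk^{-1}\bar\zeta^k
\langle A_ke,e\rangle,\]
which must be non-negative. This proves \eqref{positivity}.

It remains to study $\bm U=(U_1,\ldots,U_{n-1},U)$. Put
$Y=\bm{P}_{\clr_P}|_{\clh}$. Then
\[U_k^*Y=YS_k^*,\qquad U^*Y=YP^*,\qquad
\|Yh\|=\lim_{j\to\infty}\|P^{*j}h\|.\]
The subspaces $U^mY\clh$ increase with $m$, and their union is dense
in $\clr_P$ by minimality. Since $U_k^*$ commutes with $U$, we have
$U_k^*U_l^*U^mY=U^mYS_k^*S_l^*$. Hence the $U_k$ commute with each
other, and they are normal because $U_k^*=U^*U_{n-k}$. For a
polynomial $f$ and $h\in\clh$,
\[\|f(\bm U)^*U^mYh\|=\|Yf(\bm S)^*h\|
=\lim_{j\to\infty}\|f(\bm S)^*P^{*j}h\|
\le\|f\|_{\Gamma_n}\|U^mYh\|.\]
So $\|f(\bm U)\|\le\|f\|_{\Gamma_n}$. By polynomial convexity the
joint spectrum of $\bm U$ lies in $\Gamma_n$. Since $U$ is unitary, it
lies in $b\Gamma_n$. \qed

\vspace{0.1in}

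For $n=2$, condition \eqref{positivity} says that $A_1$ has numerical
radius at most one. Moreover $\|W_1\|\le2$ by construction, so
$(W_1,V)$ is a $\Gamma_2$-isometry by Theorem \ref{AY}. We have thus
recovered Theorem \ref{sarkar}. For $n\ge3$, Theorem \ref{model} does
not assert that the $W_k$ commute with each other, and the next two
sections show that no other model can supply a dilation in general.

\section{Failure of rational dilation in dimension at least three}

For the unit ball of a norm, the cotangent operator space at the
origin is a minimal operator space. The argument of Paulsen and Ricard
\cite{Pa1,Pi} then compares the norm with a Euclidean one and uses
creation operators on the exterior algebra. We use the same operators.
For a general set, however, the cotangent operator space is unknown.
We avoid computing it by carrying out the extremal argument of John's
ellipsoid theorem on tuples of functions in the algebra itself.

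Let $K$ be a compact Hausdorff space, $\cla$ a unital subalgebra of
$C(K)$, $w\in K$ and $\cla_w=\{f\in\cla:f(w)=0\}$. Let
$\delta_1,\ldots,\delta_d$ be linearly independent bounded scalar
point derivations at $w$. We write $\delta(f)\in\C^d$ for the column
with entries $\delta_i(f)$, and $|\cdot|$ for the Euclidean norm.

\begin{Lemma}\label{john}
After an invertible linear change of $\delta_1,\ldots,\delta_d$, the
following statements hold.

(i) $|\delta(f)|\le\sqrt d\,\|f\|_K$ for all $f\in\cla_w$.

(ii) For each $\varepsilon>0$ there are $h_1,\ldots,h_d\in\cla_w$ such
that $\delta(h_i)$ is the $i$-th standard basis vector $e_i$ and
$\sum_i|h_i|^2\le1+\varepsilon$ on $K$.
\end{Lemma}

\NI\textsf{Proof.} Consider all finite rows $g=(g_1,\ldots,g_m)$ of
elements of $\cla_w$ with $\sum_j|g_j|^2\le1$ on $K$. Let $R_g$ be the
$d\times m$ matrix with columns $\delta(g_j)$, and let $\clc$ be the
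closure of the set of all matrices $Q_g=R_gR_g^*$.

The set $\clc$ is convex, because the row
$(\sqrt{1-t}\,g,\sqrt t\,g')$ produces $(1-t)Q_g+tQ_{g'}$. It is
bounded, because for $c\in\C^m$ we have
\[|R_gc|=\Big|\delta\Big(\sum_jc_jg_j\Big)\Big|\le\|\delta\|\,|c|.\]
It contains an invertible matrix, because $\delta(\cla_w)=\C^d$. So
the determinant attains a positive maximum on $\clc$, say at $Q_0$.
Replacing $\delta$ by $Q_0^{-1/2}\delta$, we may assume that $Q_0=I$.

For $Q\in\clc$ and $0\le t\le1$ we now have $\det(I+t(Q-I))\le1$.
Differentiation at $t=0$ gives $\operatorname{tr}Q\le d$. Applied to a
row with a single entry, this is (i).

Since $I\in\clc$, there is a row $g$ for which $Q_g$ is invertible and
$\|Q_g^{-1}\|\le1+\varepsilon$. Put
\[(h_1,\ldots,h_d)=g\,R_g^*Q_g^{-1}.\]
The matrix with columns $\delta(h_i)$ is $R_gR_g^*Q_g^{-1}=I$. Also
\[\sum_i|h_i|^2\le\|R_g^*Q_g^{-1}\|^2=\|Q_g^{-1}\|\le1+\varepsilon\]
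on $K$. This proves (ii). \qed

\begin{Theorem}\label{derivations}
Suppose that a unital subalgebra $\cla$ of $C(K)$ has $d\ge3$ linearly
independent bounded point derivations at some point. Put
$k=\lceil d/2\rceil$. Then there is a contractive unital homomorphism
$\rho$ from $\cla$ into the square matrices of size $\binom{d+1}k$
such that
\[\|\rho\|_{cb}\ge c_d:=\sqrt{\frac{k(d-k+1)}{d}}
\ge\frac{\sqrt{d+2}}2>1.\]
For $d=3$ the matrices are $6\times6$, and $c_3=2/\sqrt3$.
\end{Theorem}

\NI\textsf{Proof.} Normalize $\delta$ as in Lemma \ref{john}. For
$x\in\C^d$ define
\[L(x):\Lambda^{k-1}\C^d\to\Lambda^k\C^d,\qquad L(x)\xi=x\wedge\xi.\]
Then $\|L(x)\|=|x|$, as one sees by using an orthonormal basis whose
first vector is parallel to $x$. By Lemma \ref{john}(i), the point
derivation
\[Df=d^{-1/2}L(\delta(f))\]
satisfies the hypothesis of Lemma \ref{parrott}. Let $\rho$ be the
resulting contractive homomorphism. It acts on a space of dimension
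$\binom dk+\binom d{k-1}=\binom{d+1}k$.

Put $L_i=L(e_i)$, take $h_1,\ldots,h_d$ from Lemma \ref{john}(ii), and
consider the matrix-valued function
\[F=\sum_{i=1}^dh_iL_i=L(h_1,\ldots,h_d).\]
Then $\sup_K\|F\|\le\sqrt{1+\varepsilon}$. Applying $\rho$ to the
entries of $F$ gives an operator whose only non-zero block is
$d^{-1/2}\sum_iL_i\otimes L_i$.

To estimate this block, let $(e_\alpha)_{|\alpha|=j}$ be the standard
orthonormal basis of $\Lambda^j\C^d$, and put
$\Omega_j=\sum_{|\alpha|=j}e_\alpha\otimes e_\alpha$. Then
$\|\Omega_j\|^2=\binom dj$. The number
$\langle L_ie_\alpha,e_\beta\rangle$ is $\pm1$ if $i\in\beta$ and
$\alpha=\beta\setminus\{i\}$, and it is zero otherwise. Therefore
\[\Big\langle\sum_i(L_i\otimes L_i)\Omega_{k-1},\Omega_k\Big\rangle
=\sum_{i,\alpha,\beta}\langle L_ie_\alpha,e_\beta\rangle^2
=k\binom dk,\]
and so
\[\Big\|\sum_iL_i\otimes L_i\Big\|\ge
k\binom dk^{1/2}\binom d{k-1}^{-1/2}=\sqrt{k(d-k+1)}.\]
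Thus $\|\rho\|_{cb}\ge c_d/\sqrt{1+\varepsilon}$ for every
$\varepsilon>0$. Finally, our choice of $k$ gives
$k(d-k+1)\ge d(d+2)/4$. \qed

\begin{Corollary}\label{allsets}
Let $d\ge3$, let $K\subseteq\C^d$ be compact and let $w$ be an
interior point of $K$. Then there is a commuting $d$-tuple of
$6\times6$ matrices, with joint spectrum $\{w\}$, for which $K$ is a
spectral set but not a complete spectral set. In particular, rational
dilation fails on $K$.
\end{Corollary}

\NI\textsf{Proof.} Take $\cla=\Rat(K)$ and
$\delta_i(f)=\partial f/\partial z_i(w)$ for $i=1,2,3$. These point
derivations are independent, and they are bounded by Cauchy's
estimates. Let $\rho$ be given by Theorem \ref{derivations}, and put
$T_j=\rho(z_j)$. The $T_j$ commute, each $T_j-w_jI$ is nilpotent, and
$\rho(f)=f(T)$ for all $f\in\Rat(K)$. Since $\rho$ is contractive but
not completely contractive, the result follows. \qed

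\vspace{0.1in}

If all $d$ partial derivatives are used, one gets a tuple $T$, with
$K$ as a spectral set, such that $X^{-1}TX$ can have a normal dilation
with spectrum in $K$ only when $\|X\|\|X^{-1}\|\ge\sqrt{d+2}/2$.

\section{The smallest $\Gamma_n$-contractions without a dilation}

Corollary \ref{allsets} already shows that the dilation statement of
Theorem \ref{sarkar} is false on $\Gamma_n$ for every $n\ge3$. We now
find the exact matrix size at which it breaks down. As in the example
of four $3\times3$ contractions due to Choi and Davidson \cite{CD},
the obstruction comes from four vectors in $\C^2$. Our test functions
are normalized versions of the rational functions of Agler and Young
and of Costara \cite{AY1,Co}.

Let $n\ge3$ and $\varepsilon=1/1000$, and define $r\in(0,1)$ by
\[(n-2)(1-r^2)=\varepsilon.\]
Let $E_1$ and $E_2$ be the $3\times3$ matrix units in the positions
$(1,3)$ and $(2,3)$. All products $E_iE_j$ vanish. Define
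$\bm S=(S_1,\ldots,S_n)$ by the polynomial identity
\begin{equation}\label{example}
\sum_{k=0}^n\lambda^kS_k=
\Big(I+\sqrt2\,\lambda E_1+\frac{\lambda^2}{\sqrt2}E_2\Big)
\Big(I+\lambda\big(rI+(1-r^2)E_1\big)\Big)^{n-2}.
\end{equation}
For instance, when $n=3$,
\[S_1=rI+(\sqrt2+1-r^2)E_1,\qquad
S_2=\sqrt2\,rE_1+\frac1{\sqrt2}E_2,\qquad P=\frac r{\sqrt2}E_2.\]

\begin{Theorem}\label{three}
The tuple $\bm S$ defined by \eqref{example} is a c.n.u.
$\Gamma_n$-contraction. There is a column $F$ with two entries in
$\Rat(\Gamma_n)$ such that $\|F(\bm S)\|>\sup_{\Gamma_n}\|F\|$.
Consequently $\bm S$ has no $\Gamma_n$-isometric dilation.
\end{Theorem}

\NI\textsf{Proof.} Put $m(t)=(t+r)/(1+rt)$, and define the rational
map $J:\Gamma_2\times\overline\D\to\Gamma_n$ by
\[J(z_1+z_2,z_1z_2,t)=\pi_n(z_1,z_2,m(t),\ldots,m(t)).\]
Then $\bm S=J(\sqrt2E_1,E_2/\sqrt2,E_1)$ and $w:=J(0)\in\G_n$. Let $f$
be holomorphic near $w$, and let $(a,b,c)$ be the gradient of
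$f\circ J$ at $0$. Then
\[f(\bm S)=\begin{bmatrix}f(w)I_2&Df\\0&f(w)\end{bmatrix},\qquad
\text{where}\quad
Df=\begin{bmatrix}\sqrt2\,a+c\\b/\sqrt2\end{bmatrix}.\]

Suppose that $f\in\Rat(\Gamma_n)$, $\|f\|_{\Gamma_n}\le1$ and
$f(w)=0$. Apply the Schwarz lemma to $f\circ J$ on the discs
$\lambda\mapsto(2\lambda,\lambda^2,\eta\lambda)$ and
$\lambda\mapsto(0,\lambda,\eta\lambda)$, where $\eta\in\T$. This gives
$2|a|+|c|\le1$ and $|b|+|c|\le1$. Hence
\[|Df|\le|c|+\big(2|a|^2+\tfrac12|b|^2\big)^{1/2}\le1.\]
By Lemma \ref{parrott}, $\bm S$ is a $\Gamma_n$-contraction. It is
c.n.u. because $P=r^{n-2}E_2/\sqrt2$ is nilpotent.

We now construct $F$. For $\omega\in\T$, the formula
\[h_\omega(\pi_n(z))=\sum_{i=1}^n\frac{1+\omega z_i}{1-\omega z_i}\]
defines a rational function which is holomorphic and has positive real
part on $\G_n$. Therefore
\[f_\omega=\bar\omega\,
\frac{h_\omega-h_\omega(w)}{h_\omega+\overline{h_\omega(w)}}\]
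maps $\G_n$ into $\D$ and vanishes at $w$. Put
$q_\omega=\varepsilon/|1-\omega r|^2$. Then
$\re h_\omega(w)=2+q_\omega$, and the gradient of $h_\omega\circ J$ at
$0$ is
\[\big(2\omega,\ -4\omega^2,\ 2\omega\varepsilon(1-\omega r)^{-2}\big).\]
It follows that
\[Df_\omega=\frac{2}{2+q_\omega}\,u_\omega+
\frac{q_\omega}{2+q_\omega}\,v_\omega,\]
where $u_\omega$ and $v_\omega$ are the unit vectors
\[u_\omega=\frac1{\sqrt2}\begin{bmatrix}1\\-\omega\end{bmatrix},\qquad
v_\omega=\frac{|1-\omega r|^2}{(1-\omega r)^2}
\begin{bmatrix}1\\0\end{bmatrix}.\]
If $\omega^3=-1$, then $|1-\omega r|^2\ge3/4$. Also
$1-r\le\varepsilon$. Hence
\begin{equation}\label{errors}
|Df_\omega-u_\omega|\le q_\omega\le\frac{4\varepsilon}3
\quad(\omega^3=-1),\qquad
|Df_1-v_1|\le\frac4{q_1}\le4\varepsilon.
\end{equation}
Define
\[g_j=\frac13\sum_{\omega^3=-1}\bar\omega^jf_\omega\quad(j=0,1,2),
\qquad G=\begin{bmatrix}f_1+\sqrt2\,g_0\\2g_1\end{bmatrix}.\]
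By \eqref{errors}, the vectors $Dg_0$ and $Dg_1$ are within
$4\varepsilon/3$ of $(1/\sqrt2,0)$ and $(0,-1/\sqrt2)$, respectively.
So the vector $(D(f_1+\sqrt2g_0),2Dg_1)\in\C^4$ is within
$4\varepsilon+(2+\sqrt2)4\varepsilon/3<9\varepsilon$ of
$(2,0,0,-\sqrt2)$. Therefore
\begin{equation}\label{lower}
\|G(\bm S)\|\ge\sqrt6-9\varepsilon>2.44.
\end{equation}

We claim that $\|G\|^2\le6-\frac1{16}$ on $\G_n$. For $\omega^3=-1$ we
have $f_\omega=g_0+\omega g_1+\omega^2g_2$, and so
$|g_0|^2+|g_1|^2+|g_2|^2\le1$. At a fixed point of $\G_n$ put
\[\alpha=|g_0|,\qquad\beta=|g_1|,\qquad
\gamma=(1-\alpha^2-\beta^2)^{1/2}\ge|g_2|.\]
Then
\[\|G\|^2\le(1+\sqrt2\alpha)^2+4\beta^2
=6-(\sqrt2\alpha-1)^2-4\gamma^2.\]
If the claim fails at this point, then $\gamma<\frac18$ and
$\frac9{32}<\alpha^2<\frac{25}{32}$. Consequently
\[\alpha^2\beta^2>\alpha^2\Big(\frac{63}{64}-\alpha^2\Big)
>\frac{325}{2048}>\frac19.\]
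On the other hand, for one of the three roots $\omega$ the angle
between $g_0$ and $\omega g_1$ is at most $\pi/3$. For this root,
\[1-\gamma^2+\alpha\beta\le|g_0+\omega g_1|^2
=|f_\omega-\omega^2g_2|^2\le(1+\gamma)^2.\]
Hence $\alpha\beta\le2\gamma+2\gamma^2<\frac9{32}<\frac13$. This
contradiction proves the claim. In particular $\|G\|<2.437$ on $\G_n$.

Finally, for $0<\tau<1$ the function
$G_\tau=G(\tau s_1,\tau^2s_2,\ldots,\tau^np)$ has entries in
$\Rat(\Gamma_n)$ and obeys the same bound on $\Gamma_n$. Moreover
$G_\tau(\bm S)\to G(\bm S)$ as $\tau\to1$. By \eqref{lower} we may
take $F=G_\tau$ with $\tau$ close to $1$. \qed

\vspace{0.1in}

Smaller matrices cannot work. The next result is known (see
\cite{A2,Pa1,Me}), and we include its short proof.

\begin{Proposition}\label{two}
Every contractive unital homomorphism $\rho$ from a unital subalgebra
$\cla$ of $C(K)$ into the $2\times2$ matrices is completely
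contractive.
\end{Proposition}

\NI\textsf{Proof.} We may assume that $\cla$ is closed. The
commutative algebra $\rho(\cla)$ has dimension at most two and has a
common eigenvector. Let $\chi$ be the corresponding character of
$\cla$. Then $\rho(\ker\chi)$ has dimension at most one. Since
contractive linear functionals are completely contractive, $\rho$ is
completely contractive on $\ker\chi$.

Let $F$ be a square matrix over $\cla$ with $\|F\|<1$, and put
$C=\chi(F)$, so that $\|C\|<1$. The M\"obius map
\[\Psi_C(X)=(I-CC^*)^{-1/2}(X-C)(I-C^*X)^{-1}(I-C^*C)^{1/2}\]
preserves the open unit ball of operators and has inverse $\Psi_{-C}$.
The entries of $\Psi_C(F)$ lie in $\ker\chi$. Hence
$\rho(F)=\Psi_{-C\otimes I_2}(\rho(\Psi_C(F)))$ has norm less than
one. \qed

\begin{Theorem}\label{range}
Let $n\ge2$ and $k\ge1$. Every $\Gamma_n$-contraction on $\C^k$ has a
$\Gamma_n$-isometric dilation if and only if $n=2$ or $k\le2$.
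\end{Theorem}

\NI\textsf{Proof.} For $n=2$ use Theorem \ref{AY}. For $k=2$ use
Proposition \ref{two} and Theorem \ref{arveson}; the case $k=1$
follows by doubling the tuple. For $n\ge3$ and $k\ge3$, take the
direct sum of the tuple in Theorem \ref{three} with the zero tuple on
$\C^{k-3}$. \qed

\section{Concluding Remarks}

\NI\textsf{(I) Other domains and algebras:}

Corollary \ref{allsets} applies to the closure of every bounded domain
in $\C^d$, $d\ge3$. It therefore contains the failure of rational
dilation on the tetrablock, the pentablock, the hexablock and the
generalized tetrablocks proved in \cite{MR,X1,GMPP,X2}, with a uniform
bound on the size of the matrices. Theorem \ref{derivations} applies
equally to the polynomials on $K$ and to $H^\infty(\Omega)$. It also
applies to singular curves. For example, the Taylor coefficients of
orders $3$, $4$ and $5$ are independent point derivations of the
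subalgebra $\C+z^3A(\D)$ of the disc algebra.

\vspace{0.1in}

\NI\textsf{(II) Dimension two:}

In $\C^2$, the lack of smoothness of the bidisc and of $\Gamma_2$ is
essential. Meyer \cite{Me} found $3\times3$ counterexamples on all
strongly pseudoconvex domains. One suitable boundary point is in fact
enough.

\begin{Proposition}\label{balls}
Let $d\ge2$ and let $K\subseteq\C^d$ be compact. Suppose that
$B'\subseteq K\subseteq B$, where $B'$ and $B$ are closed Euclidean
balls of positive radius with a common boundary point. Then $K$ is a
spectral set, but not a complete spectral set, for some tuple of
$3\times3$ matrices. This applies to the closure of every bounded
domain with $C^2$ boundary.
\end{Proposition}

\NI\textsf{Proof.} We may assume that $B$ is the unit ball and that
$B'$ has radius $\kappa\le1$ and centre $(1-\kappa)e_1$. For $0<a<1$
let
\[\psi_a(z)=\frac{\big(z_1+a,\ \sqrt{1-a^2}\,z_2,\ \ldots,\
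\sqrt{1-a^2}\,z_d\big)}{1+az_1}.\]
This is an automorphism of $B$, and neither it nor its inverse has
poles on $B$. For small $\eta>0$ put $a=1-\eta/\kappa$ and $b=1-\eta$,
and define
\[J=(1-\kappa)e_1+\kappa\psi_a:B\to B',\qquad
g=\psi_b^{-1}:B\to B.\]
Then $J(0)=be_1=:w$ and $g(w)=0$. The derivative of $g\circ J$ at $0$
is diagonal, with entries
$\mu,\sqrt{\kappa\mu},\ldots,\sqrt{\kappa\mu}$, where
\[\mu=\frac{\kappa(1-a^2)}{1-b^2}=\frac{2-\eta/\kappa}{2-\eta}.\]
For $f\in\Rat(K)$, let $Df$ be the column formed by the first two
partial derivatives of $f\circ J$ at $0$. By the Schwarz lemma,
$|Df|\le\|f\|_K$ when $f(w)=0$. So Lemma \ref{parrott} gives a tuple
$T$ of $3\times3$ matrices with $K$ as a spectral set. The column $F$
with entries $g_1,g_2$ has norm at most one on $K$, while
\[\|F(T)\|^2=\mu^2+\kappa\mu\longrightarrow1+\kappa
\qquad(\eta\to0).\]
This proves the first statement. For a domain with $C^2$ boundary,
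take as the common point a boundary point farthest from the origin.
\qed

\vspace{0.1in}

\NI\textsf{(III) Open questions:}

We have not classified the domains in $\C^2$ on which rational
dilation holds, and we do not know whether the size $6$ in Corollary
\ref{allsets} can be lowered for all $K$. Also, our counterexamples
define completely bounded homomorphisms, so they leave the following
question open.

\NI\textsf{Problem:} For $n\ge3$, is every $\Gamma_n$-contraction
similar to one which has a $\Gamma_n$-isometric dilation?

\begin{thebibliography}{99}

\bibitem{A1} J. Agler, \textit{Rational dilation on an annulus}, Ann.
of Math. 121 (1985), 537--563.

\bibitem{A2} J. Agler, \textit{Operator theory and the Carath\'eodory
metric}, Invent. Math. 101 (1990), 483--500.

\bibitem{AY1} J. Agler and N. J. Young, \textit{A commutant lifting
theorem for a domain in $\C^2$ and spectral interpolation}, J. Funct.
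Anal. 161 (1999), 452--477.

\bibitem{AY2} J. Agler and N. J. Young, \textit{A model theory for
$\Gamma$-contractions}, J. Operator Theory 49 (2003), 45--60.

\bibitem{An} T. And\^o, \textit{On a pair of commutative
contractions}, Acta Sci. Math. (Szeged) 24 (1963), 88--90.

\bibitem{Ar} W. Arveson, \textit{Subalgebras of $C^*$-algebras II},
Acta Math. 128 (1972), 271--308.

\bibitem{BS} J. A. Ball and H. Sau, \textit{Rational dilation of
tetrablock contractions revisited}, J. Funct. Anal. 278 (2020),
108275.

\bibitem{BP} B. Bisai and S. Pal, \textit{A Nagy-Foias program for a
c.n.u. $\Gamma_n$-contraction}, arXiv:2110.03436.

\bibitem{BR} S. Biswas and S. Shyam Roy, \textit{Functional models of
$\Gamma_n$-contractions and characterization of
$\Gamma_n$-isometries}, J. Funct. Anal. 266 (2014), 6224--6255.

\bibitem{CD} M.-D. Choi and K. R. Davidson, \textit{A $3\times3$
dilation counterexample}, Bull. Lond. Math. Soc. 45 (2013), 511--519.

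\bibitem{Co} C. Costara, \textit{On the spectral Nevanlinna--Pick
problem}, Studia Math. 170 (2005), 23--55.

\bibitem{DM} M. A. Dritschel and S. McCullough, \textit{The failure of
rational dilation on a triply connected domain}, J. Amer. Math. Soc.
18 (2005), 873--918.

\bibitem{GMPP} A. Gupta, S. Mandal, A. Pal and B. Paul,
\textit{Operator theory on domains arising from $\mu$-synthesis:
functional models and rational dilation}, arXiv:2612.00107.

\bibitem{GPP} A. Gupta, A. Pal and B. Paul, \textit{On the dilation
theory and canonical decomposition of $\Theta_n$-contractions},
arXiv:2608.03574.

\bibitem{MPP} S. Mandal, A. Pal and B. Paul, \textit{Functional models
for $\Gamma_n$-contractions}, arXiv:2512.24353.

\bibitem{MR} S. Mandal and S. K. Ray, \textit{Failure of rational
dilation on the tetrablock via Parrott homomorphisms},
arXiv:2609.37698.

\bibitem{Me} R. Meyer, \textit{Finite dimensional quotients of
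commutative operator algebras}, arXiv:funct-an/9710001.

\bibitem{Mi} G. Misra, \textit{Completely contractive Hilbert modules
and Parrott's example}, Acta Math. Hungar. 63 (1994), 291--303.

\bibitem{P1} S. Pal, \textit{Rational dilation on the symmetrized
tridisc: failure, success and unknown}, preprint, 2016.

\bibitem{P2} S. Pal, \textit{Dilation, functional model and a complete
unitary invariant for $C_{\cdot0}$ $\Gamma_n$-contractions},
arXiv:1708.06015.

\bibitem{PT} S. Pal and N. Tomar, \textit{Operators associated with a
domain in $\C^4$ and applications}, arXiv:2507.14589.

\bibitem{Par} S. Parrott, \textit{Unitary dilations for commuting
contractions}, Pacific J. Math. 34 (1970), 481--490.

\bibitem{Paul} B. Paul, \textit{The families of
$\Gamma_n$-contractions having non-commutative fundamental operators},
arXiv:2609.39711.

\bibitem{Pa1} V. I. Paulsen, \textit{Representations of function
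algebras, abstract operator spaces, and Banach space geometry}, J.
Funct. Anal. 109 (1992), 113--129.

\bibitem{Pa2} V. I. Paulsen, \textit{Completely Bounded Maps and
Operator Algebras}, Cambridge University Press, 2002.

\bibitem{Pi} G. Pisier, \textit{Introduction to Operator Space
Theory}, Cambridge University Press, 2003.

\bibitem{S} J. Sarkar, \textit{Operator theory on symmetrized bidisc},
Indiana Univ. Math. J. 64 (2015), 847--873; arXiv:1207.1862.

\bibitem{NF} B. Sz.-Nagy and C. Foias, \textit{Harmonic Analysis of
Operators on Hilbert Space}, North-Holland, 1970.

\bibitem{X1} \textit{On rational dilation on two domains associated
with the $\mu$-synthesis}, preprint, arXiv:2612.14194.

\bibitem{X2} \textit{Brown--Halmos characterization of Toeplitz
operators and failure of rational dilation on a generalized
tetrablock}, preprint, arXiv:2612.09935.

\end{thebibliography}

\end{document}
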